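\documentclass[11pt]{article}
\usepackage[a4paper,left=2.5cm,right=2.5cm,bottom=4cm,top=3.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem*{theon}{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\dA}{\mathbb{A}}
\newcommand{\dB}{\mathbb{B}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\dQ}{\mathbb{Q}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\dZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\sY}{\mathscr{Y}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Kb}{\overline{K}}
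\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{\textbf{Mumford's construction for maximally degenerate Calabi-Yau varieties over local fields}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a maximally degenerate Calabi-Yau variety of any dimension over a $p$-adic field, or over a local field of positive characteristic, acquires after a finite extension a projective minimal model whose special fibre is a union of toric varieties. The model is found by showing that the solution of a certain non-archimedean Monge-Amp\`ere equation is algebraic.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Mumford \cite{Mu} attached to a totally degenerate abelian variety over a $p$-adic field a family of projective models whose special fibres are unions of toric varieties. Gubler \cite{Gu} expressed the measures of these models by volumes of polytopes, and Yifeng Liu \cite{Liu} passed to the limit to obtain a non-archimedean Calabi-Yau theorem. All of this rests on the uniformization by a torus.

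A general Calabi-Yau variety $X$ has no such uniformization. Nevertheless, the programs of Kontsevich-Soibelman \cite{KS} and Gross-Siebert \cite{GS} suggest that the same picture should persist when $X$ is maximally degenerate. Two questions come first. Both allow a finite extension of the base field.
\begin{description}
\item[(M)] Does $X$ have a minimal model, that is, a projective log canonical model with reduced special fibre and trivial canonical sheaf?
\item[(T)] Can the components of the special fibre be taken to be toric?
\end{description}

In residue characteristic zero, (M) follows from semistable reduction and the minimal model program \cite{Fu,NX}. In residue characteristic $p$, the semistable minimal model program is available for surfaces \cite{TY} and, under resolution hypotheses, for threefolds \cite{HW}. We know of no earlier general answer to (M) or (T) over $p$-adic fields in arbitrary dimension. Here we answer both, for every dimension and every $p$.

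Let $K$ be a finite extension of $\dQ_p$ or $\mathbb{F}_p((\varpi))$, and let $k$ be the completion of its algebraic closure $\Kb$. Let $X$ be a smooth projective geometrically connected variety over $K$ of dimension $d\geq1$, with a nowhere vanishing $d$-form $\Omega$. Let $X^{\an}$ be the Berkovich space of $X_k$, and put $\trop=(\log|t_1|,\dots,\log|t_d|):(\mathbb{G}_m^d)^{\an}\to\dR^d$.

We call $X$ \emph{maximally degenerate} if there are rational functions $t_1,\dots,t_d$ on $X_{\Kb}$ which identify an open subset $\dA\subset X^{\an}$ with $\trop^{-1}(U)$, for some non-empty open $U\subset\dR^d$, in such a way that, after rescaling $\Omega$,
\begin{equation}\label{chart}
\Omega=u\cdot\dlog t_1\wedge\cdots\wedge\dlog t_d,\qquad |u-1|<1\ \text{ on }\dA.
\end{equation}
This is the local form of the usual condition that the essential skeleton \cite{KS,Te} has dimension $d$. It asks for one arbitrarily small piece of the expected torus fibration. It holds, for instance, if some model is semistable at a point where $d+1$ components meet and $\Omega$ generates the dualizing sheaf there.

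\begin{theon}[Theorem \ref{theo_main}]
Let $X$ be maximally degenerate and let $L$ be an ample line bundle on $X$. After a finite extension of $K$, there is a normal projective model $\sX$ of $X$, on which a power of $L$ extends to an ample line bundle, with the following properties. The dualizing sheaf of $\sX$ is trivial, the special fibre $\widetilde{\sX}$ is reduced, the pair $(\sX,\widetilde{\sX})$ is log canonical, and the normalization of $\widetilde{\sX}$ is a disjoint union of toric varieties.
\end{theon}

We use neither resolution of singularities nor the minimal model program. Instead we reverse the order of \cite{Liu}: we first construct a metric, then compute its measure, and only then show that it comes from a model.
\begin{itemize}
\item Section \ref{sec_theta} constructs substitutes for theta functions. The tool is an approximate Cartier operator, obtained from the flatness of absolute integral closures \cite{HH,Bh}.
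\item Section \ref{sec_chart} uses them as coordinates on further polyannuli in $X^{\an}$. Weak N\'eron models show that finitely many suffice. Each of them carries a convex body.
\item Section \ref{sec_measure} shows, by the residue theorem, that these bodies are rational polytopes, and computes the measures of certain envelopes.
\item Section \ref{sec_model} uses this computation to produce a section at every vertex of every polytope. These sections define the model.
\end{itemize}

The closest earlier work is that of Blum and Yuchen Liu \cite{BL}. In residue characteristic zero they construct valuatively independent bases by means of the minimal model program, and Yang Li \cite{Li} relates such bases to the Monge-Amp\`ere equation. Proposition \ref{prop_theta} is a partial analogue of their theorem; here it is used to construct minimal models. The functions $c_v$ below are modelled on Witt Nystr\"om's Chebyshev transform \cite{WN}, and Lemma \ref{lem_lift} is in the spirit of the lifting theorems of \cite{B+}.

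Throughout, $\log$ is normalized by $\log|K^\times|=\dZ$. Inequalities between vectors are meant coordinatewise, and $\one=(1,\dots,1)$. Metrics are written additively, so that a section $s$ of $L^a$ gives a singular metric $\frac1a\log|s|$ on $L$.

\section{Theta functions}\label{sec_theta}

In this section, we construct sections which have a prescribed leading term and are as small as possible at finitely many given points.\\

{\em Divisorial points.} We may assume that $L$ is very ample. Put $R_a=H^0(X_{\Kb},L^a)$ and $R=\bigoplus_a R_a$. We identify $U$ with the skeleton of $\dA$ and fix $x\in U$ whose coordinates, together with $1$, are linearly independent over $\dQ$. Polyannuli form a basis of neighbourhoods of $x$. So after shrinking $U$ and enlarging $K$, we may assume that $U$ is convex, that \eqref{chart} is defined over $K$, and that some $s_0\in H^0(X,L)$ has no zero on $\dA$.

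A point $y\in X^{\an}$ is \emph{divisorial} if it corresponds to a component of the special fibre of a normal model with geometrically reduced special fibre, over a finite extension of $K$. The dualizing sheaf of the model defines a norm $\|\cdot\|_y$ on $d$-forms. A wedge of logarithmic differentials has norm at most $1$. The rational points of $U$ are divisorial, and $\|\Omega\|_y=1$ there. For $s\in R_a$ and a finite set $V$ of divisorial points, we write
\[
w_y(s)=\log|s/s_0^a|(y),\qquad w(s)=(w_v(s))_{v\in V}\in\dR^V .
\]

Given $V$, choose a model which has the points of $V$ among its components and on which $L^l$ extends to an ample line bundle. For suitable $l$, there are sections $x_0,\dots,x_d$ of this bundle without common zero. We call them a \emph{projection adapted to $V$}. Let $O$ be the ring of integers of the field of definition, with uniformizer $\varpi$; we enlarge $O$ whenever convenient. Put
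\[
S=O[x_0,\dots,x_d],\qquad \chi=\tfrac1l\max_i\log|x_i|,
\]
and let $R^\circ$ be the integral closure of $S$ in the section ring over $O[1/\varpi]$. By the reduced fibre theorem, we may assume that $R^\circ/\varpi$ is geometrically reduced. Its minimal primes correspond to the components. Izumi's theorem \cite{Re}, applied at the vertex of the cone $R^\circ$, gives for any two divisorial points a constant $C$ with
\begin{equation}\label{izumi}
|w_y(s)-w_{y'}(s)|\leq Ca\qquad(0\neq s\in R_a).
\end{equation}

{\em An approximate Cartier operator.} Let $S^+$ be the absolute integral closure of $S$. By Hochster-Huneke \cite{HH} in characteristic $p$, and by Bhatt \cite{Bh} in mixed characteristic, $S^+/\varpi^j$ is flat over $S/\varpi^j$ for all $j$. Gradings below may have rational degrees.

\begin{lem}\label{lem_lift}
Let $R'\supset S$ be a finite extension of graded domains, $\fq\subset R'$ a homogeneous prime, and $\fp=\fq\cap S$. Let $\bar\lambda:R'/\fq\to S/\fp$ be a homogeneous $S$-linear map which extends to every finite extension domain of $R'/\fq$. Then $\bar\lambda$ is induced by a homogeneous $S$-linear map $\lambda:R'\to S$.
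\end{lem}
\begin{proof}
By flatness, $R'\to S^+/\varpi^j$ factors through a finite free $S/\varpi^j$-module $E$. The same is then true of $R'\to R''/\varpi^j$ for some finite extension $R''\subset S^+$ of $R'$. Choose a prime $\fq''$ of $R''$ over $\fq$ and extend $\bar\lambda$ to $R''/\fq''$. The resulting map $E\to S/(\fp,\varpi^j)$ lifts to $S/\varpi^j$, since $E$ is free. Restricting to $R'$ and taking a homogeneous component, we get a lift of $\bar\lambda$ modulo $\varpi^j$. The sets of such lifts are finite and non-empty, so their inverse limit is non-empty.
\end{proof}

Suppose that $R'$ is normal and contains $R^\circ$, and let $g\in R'[1/\varpi]$ be homogeneous. Let $\Omega_{\dP}$ be the standard generator of $\omega_{\dP^d}(d+1)$. By duality for the finite map $X\to\dP^d$, there is a unique $s=\lambda_*(g)\in R$ such that $\lambda(gr)=\Tr(rs\Omega)/\Omega_{\dP}$ for all $r\in R^\circ$. Complete at the prime $\varpi S$, which separates the components, and use that $\Hom_S(R^\circ,S)$ is the dualizing module of $R^\circ$. This gives, for every component $y$,
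\begin{equation}\label{trace}
|\lambda_*(g)|_\chi(y)\cdot\|\Omega\|_y\leq\max_{y'\mapsto y}|g|_\chi(y').
\end{equation}

By the \emph{Laurent expansion} of $s\in R_a$ we mean that of $s/s_0^a$ on $\dA$.

\begin{lem}\label{lem_cartier}
Let $y_0\in U$ be rational and $V$ a finite set of divisorial points. There are $(a_0,m_0)\in\dZ\times\dZ^d$ and $C$ with the following property. Let $q$ be a power of $p$. Let $f\in R_{qa-a_0}$ have at $y_0$ a unique dominant term $ct^{qm-m_0}$, with $|c|=1$. Then there is $s\in R_a$, in which $t^m$ has coefficient $1$, such that
\[
w_v(s)+\log\|\Omega\|_v\leq\frac{w_v(f)+C}{q}\qquad(v\in V).
\]
\end{lem}
\begin{proof}
Take a projection adapted to $V\cup\{y_0\}$. Let $A$ be the quotient of $R^\circ$ by the prime of $y_0$, and put $\bar S=S/\varpi$.

For a domain $T$ finite over $\bar S$, the module $\omega_T=\Hom_{\bar S}(T,\bar S)$ has a smallest non-zero submodule $\tau(T)$ stable under the Cartier operator (the parameter test module, see \cite{BST}). It is graded if $T$ is. Restriction commutes with the Cartier operator. Hence, for a finite extension $T\subset T'$, every element of $\tau(T)$ extends to an element of $\tau(T')$.

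Fix a homogeneous $0\neq\eta\in\tau(A)$. It is a $d$-form on the component $y_0$, with values in some power $L^{a_0}$. So it is a rational function of $t$ times the reduction of $s_0^{a_0}\Omega$, suitably scaled. Let $m_0$ be the lexicographic leading exponent of that function.

Scale $f$ so that $|f|_\chi(y_0)=1$. Let $R'$ be the normalization of $R^\circ$ in the field obtained by adjoining $q$-th roots of $f$ and of homogeneous generators of $R^\circ$. Let $\fq$ lie over $y_0$. Then $R'/\fq\supset A^{1/q}$. Extend $\eta^{1/q}\in\tau(A^{1/q})$ to a homogeneous $\bar\lambda\in\tau(R'/\fq)$, lift it by Lemma \ref{lem_lift}, and put $s=\lambda_*(f^{1/q})$.

By construction, the reduction of $s\Omega$ at $y_0$ is the image of $\bar f\eta$ under the iterated Cartier operator. As $\bar f\eta$ has leading monomial $t^{qm}\dlog t$, this image has leading monomial $t^m\dlog t$. Divide $s$ by its coefficient of $t^m$. The inequality follows from \eqref{trace}, because all rescalings together contribute $O(1/q)$.
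\end{proof}

{\em Minimal sections.} The Laurent expansion of $0\neq s\in R_a$ has a unique dominant term $ct^m$ at $x$. We put $\nu(s)=(a,m)$, and call $s$ \emph{normalized} if $|c|=1$. The values of $\nu$ form a semigroup $\Gamma$ which generates $\dZ^{d+1}$ and has $\dim R_a$ elements of degree $a$. Let $\Sigma$ be the interior of the convex cone spanned by $\Gamma$.

\begin{prop}\label{prop_theta}
(a) We have $\|\Omega\|_y\leq1$ for every divisorial point $y$.

(b) Let $V\subset U\cap\dQ^d$ be finite and $\gamma\in\Sigma\cap\dZ^{d+1}$. There is a normalized section $\theta_\gamma$, defined over $K$, with $\nu(\theta_\gamma)=\gamma$, such that $w(\theta_\gamma)\leq w(s)/M$ for all $M\geq1$ and all normalized $s$ with $\nu(s)=M\gamma$.
\end{prop}
\begin{proof}
At first let $V$ be any finite set of divisorial points, and write $\gamma=(a,m)$. Let $\cK\subset\dR^V$ be the closure of the set of vectors which are $\geq w(s_1)/M$ for some $M$ and some normalized $s_1$ with $\nu(s_1)=M\gamma$. It is non-empty, it is convex because sections can be multiplied, and it is bounded below by \eqref{izumi}.

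Fix such an $s_1$. Choose finitely many normalized sections whose exponents generate $\dZ^{d+1}$ and span a cone with $\gamma$ in its interior. Choose a small rational simplex $\sigma$ around $x$ on which these sections and $s_1$ keep their dominant terms. Take $(a_0,m_0)$ from Lemma \ref{lem_cartier}, applied to a rational $y_0\in\sigma$ and to $V$ together with the vertices of $\sigma$.

For all large $r$, the vector $r\gamma-(a_0,m_0)$ is the exponent of a product of the chosen sections. So for large $q$ we can apply the lemma to $f=s_1^js_2$, where $s_2$ is one of finitely many such products. For any $\epsilon>0$ we obtain $s\in R_a$, in which $t^m$ has coefficient $1$, with
\[
w_v(s)+\log\|\Omega\|_v\leq w_v(s_1)/M+\epsilon\qquad(v\in V),
\]
and with $w_v(s)\leq\langle m,v\rangle+\epsilon$ at the vertices of $\sigma$. If $\epsilon$ is small, the last inequalities force $t^m$ to dominate at the interior point $x$. So $s$ is normalized and $\nu(s)=\gamma$. In particular, $\cK$ is stable under subtraction of $(\log\|\Omega\|_v)_v$. Since $\cK$ is bounded below, (a) follows.

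Now let $V\subset U\cap\frac1N\dZ^d$. If $s$ is defined over $K'$, apply to it a $K$-linear projection $K'\to K$ of norm one. No Laurent coefficient increases, so we may assume that $s$ is defined over $K$. Then $w(s)\in\frac1N\dZ^V$. Hence for each $w\in\cK$ there is a normalized $s$ over $K$ with $\nu(s)=\gamma$ and $w(s)\leq\lfloor w\rfloor$, where we round down to $\frac1N\dZ^V$.

Among the normalized sections over $K$ with exponent $\gamma$, let $\theta_\gamma$ minimize $\sum_v w_v$. Suppose some $w\in\cK$ had a coordinate smaller than that of $w(\theta_\gamma)$. Rounding down $(1-\epsilon)w(\theta_\gamma)+\epsilon w$, for small $\epsilon$, would contradict minimality.
\end{proof}

We record two consequences. First, every lattice point of $\Sigma$ is in $\Gamma$. So the slice $a=1$ of $\Sigma$ has finite volume, hence is bounded, and
\begin{equation}\label{codim}
\#\{\gamma\in\Sigma\cap\dZ^{d+1}\text{ of degree }a\}=\dim R_a-O(a^{d-1}).
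\end{equation}
Second, if $s=\sum c_\gamma\theta_\gamma\in R_a$, then
\begin{equation}\label{orth}
w(c_\gamma\theta_\gamma)\leq w(s)\quad\text{for all }\gamma.
\end{equation}
Indeed, minimality gives this for the summand which dominates at $x$. Subtract that summand and repeat.

\section{Toric charts}\label{sec_chart}

In this section, we use the $\theta_\gamma$ as coordinates. From now on $V$ is a finite subset of $U\cap\frac1N\dZ^d$.\\

{\em Cells.} The number $c_v(\gamma)=w_v(\theta_\gamma)$ does not depend on the set $V$ containing $v$. It is homogeneous and subadditive in $\gamma$, so it extends to a convex function on $\Sigma$. At a point of differentiability, each partial derivative of $c_v$ is a limit of differences of values at neighbouring lattice points, hence lies in $\frac1N\dZ$. Therefore $c_v$ is locally the maximum of finitely many rational linear forms; this is Thurston's argument \cite{Th}. A \emph{cell} is a maximal open convex cone $C\subset\Sigma$ on which all $c_v$ with $v\in V$ are linear. The closures of the cells cover $\Sigma$.

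Fix a cell $C$ and a basis of $\dZ^{d+1}$ contained in it, and let $\theta_0,\dots,\theta_d$ be the corresponding sections. Put $R_C=R[1/\theta_0\cdots\theta_d]$. For $\gamma=(a,m)\in\dZ^{d+1}$, write $z^\gamma=\zeta^az_1^{m_1}\cdots z_d^{m_d}$ for the Laurent monomial in the $\theta_i$ with exponent $\gamma$. Put
\[
\xi_v=(\log|z_i|(v))_i\in\tfrac1N\dZ^d,\qquad \nabla_C=\text{the convex hull of the }\xi_v .
\]
The $z_i$ are coordinates on a small polyannulus around $x$. So every homogeneous $f\in R_C$ has there an expansion $f=\sum c_\gamma z^\gamma$.

\begin{lem}\label{lem_exp}
(a) Every term satisfies $w(c_\gamma z^\gamma)\leq w(f)$.

(b) For $\xi\in\nabla_C$, the formula $\log|f|=\sup_m(\log|c_m|+\langle m,\xi\rangle)$, for $f$ of degree zero, defines a point $\iota(\xi)\in X^{\an}$. We have $\iota(\xi_v)=v$. If $\xi$ is rational, then $\iota(\xi)$ is divisorial and $\|\Omega\|_{\iota(\xi)}=\|\dlog z\|_{\iota(\xi)}=1$.

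(c) For each $M$ there is $n(M)$, independent of $V$ and $C$, with $\#(\nabla_C\cap\frac1M\dZ^d)\leq n(M)$.
\end{lem}
\begin{proof}
(a) For large $j$, the exponent of $f\cdot(\theta_0\cdots\theta_d)^j\in R$ lies in $C$, where $c_v(\gamma)=w_v(z^\gamma)$. So Proposition \ref{prop_theta} gives the inequality for the term which dominates at $x$. Subtract this term and repeat. Each term is reached after finitely many steps.

(b) By (a), the series converge over the half-open segment $[x,\xi)$. So the formula is a limit of multiplicative norms. It extends the Gauss norm of radius $\xi$ on $k(z)$, hence is divisorial for rational $\xi$.

By (a) again, $|\cdot|_{\iota(\xi_v)}\leq|\cdot|_v$ on the degree zero part of $R_C$, with equality on Laurent polynomials in $z$. This gives a map between the two reductions of that ring. Both the source and the image are domains of transcendence degree $d$. So the map is injective, and the two norms agree.

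The derivations $z_i\partial/\partial z_i$ do not increase the norm at $\iota(\xi)$, so they act on its residue field. Hence $\|\dlog z\|_{\iota(\xi)}=1$ for rational $\xi$. The function $J=\dlog z/\Omega$ belongs to $R_C$ and satisfies $w(J)\leq0$. By (a), $|J|\leq1$ at $\iota(\xi)$. Thus $\|\Omega\|_{\iota(\xi)}\geq1$, and equality holds by Proposition \ref{prop_theta}(a).

(c) Fix a finite extension $K_M/K$ with value group $\frac1M\dZ$, and a weak N\'eron model of $X_{K_M}$. Let $n(M)$ be its number of components. The $\theta_i$ are defined over $K$. So for $\xi\in\frac1M\dZ^d$, the restriction of $\iota(\xi)$ to $K_M(X)$ has value group $\frac1M\dZ$. As the residue field of $K_M$ is perfect, this valuation is the generic point of the special fibre of a smooth birational model.

By the mapping property \cite[3.5, Proposition 4]{BLR}, a neighbourhood of that point maps to the weak N\'eron model. On the target $\Omega$ is integral, by Proposition \ref{prop_theta}(a). On the source it is a generator, by (b). So the map is \'etale, and the valuation is that of a component. Different $\xi$ give different valuations.
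\end{proof}

To the cell $C$ we attach the rational affine subspace
\[
\Pi_C=\bigl\{w(\zeta)+(\langle m,\xi_v\rangle)_v\;\big|\;m\in\dR^d\bigr\}\subset\dR^V/\dR\one .
\]

\begin{lem}\label{lem_finite}
One can choose $V$ so that, for each cell $C$, some $\xi_v$ is an interior point of $\nabla_C\subset\dR^d$, and so that only finitely many subspaces $\Pi_C$ occur.
\end{lem}
\begin{proof}
Let $V_N$ be the set of points of $\frac1N\dZ^d$ in a fixed closed rational cube in $U$. Suppose that $\dim\nabla_C\geq j$ for all cells of $V_N$. This holds for $j=0$ once $V_N$ is non-empty.

Let $C$ be a cell of $V_{MN}$ with $\dim\nabla_C=j$. Since $C$ lies in a cell of $V_N$, the set $\nabla_C$ contains a $j$-simplex $\sigma$ with vertices in $\frac1N\dZ^d$. Take a vertex of $\sigma$ as the origin, and let $\Lambda$ be the intersection of $\frac1N\dZ^d$ with the span of $\sigma$. The simplex $j\sigma$ contains a fundamental domain of $\Lambda$. So the points of $\nabla_C$ in one class modulo $\Lambda$ can be translated together into $(j+1)\nabla_C\cap\Lambda$. By Lemma \ref{lem_exp}(c), each class contains at most $n((j+1)N)$ of them.

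On the other hand, the $\xi_v$ are distinct by Lemma \ref{lem_exp}(b). Hence $\#V_{MN}\leq n((j+1)N)M^j$. If $j<d$, this is impossible for large $M$. By induction we may assume $j=d$.

The same count now bounds the volume of $\nabla_C$, independently of $M$ and $C$. So, in the affine coordinates given by $\sigma$, the set $\nabla_C$ lies in a bounded box and $\Lambda$ has bounded denominators. Thus $\partial\nabla_C$ contains $O(M^{d-1})$ points of $\frac1M\Lambda$, and for large $M$ some $\xi_v$ is interior.

Fix such an $M$. Up to affine transformations, only finitely many configurations $(\xi_v)$ occur. So $\Pi_C$ is defined by equations $\sum r_vw_v=\sum r_vw_v(\zeta)$, with integer vectors $r$ from a finite list. The right-hand sides lie in $\frac1{MN}\dZ$, and they are bounded by \eqref{izumi} applied to $\theta_0$.
\end{proof}

{\em Tiles.} We fix such a $V$ for the rest of the paper. For each of the finitely many $d$-planes $\Pi$, we choose one cell $C$ with $\Pi_C=\Pi$, with its functions $\theta_i,\zeta,z_i$, and a point $v_0\in V$ with $\xi_{v_0}$ interior. We use $m$ as a coordinate on $\Pi$, and measure volumes by it.

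The expansions converge over the interior of $\nabla_C$. So they define a section of $z$, from $\trop^{-1}(\mathrm{int}\,\nabla_C)$ to $X^{\an}$. By Lemma \ref{lem_exp}, the constant term of $J$ has norm one and dominates there. Hence $z$ is \'etale along the section, which is therefore an open immersion. We denote its image by $\dA_\Pi$.

Let $\dB=\{b\in\dR_{>0}^V\mid\sum b_v=1\}$ and $\xi_b=\sum b_v\xi_v$. By Lemma \ref{lem_exp}(a), if $y\in\dA_\Pi$ lies over $\xi_b$ and $f\in R_C$ has degree $a$, then
\begin{equation}\label{convex}
\log|f/\zeta^a|(y)\leq\langle b,w(f)-aw(\zeta)\rangle .
\end{equation}

\begin{lem}\label{lem_exact}
For $0\neq s\in R_a$ with $a>0$, the following are equivalent:

(a) $w(s)/a\in\Pi$;

(b) equality holds in \eqref{convex} for $f=s$, for some $b\in\dB$ and some $y$;

(c) some term of $s$ has $w(c_\gamma z^\gamma)=w(s)$.

In that case this term strictly dominates all others on $\dA_\Pi$.
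\end{lem}
\begin{proof}
Choose $b\in\dB$ with $\xi_b=\xi_{v_0}$. Then (a) gives equality at $y=v_0$. If (b) holds, some term attains the bound, and (c) follows because all $b_v>0$. Clearly (c) implies (a). Finally, a term which dominates weakly at the vertices of $\nabla_C$ dominates strictly in its interior.
\end{proof}

We call such a section \emph{$\Pi$-exact}, with \emph{exponent} $\gamma=(a,m)$ and \emph{weight} $w(s)/a$. The weight is the point $m/a$ of $\Pi$. The \emph{tile} $T_\Pi$ is the closure of the set of these weights. It is convex, compact by \eqref{izumi}, and has non-empty interior in $\Pi$.

Every $\theta_\gamma$ is exact for some $\Pi$. By \eqref{orth} at $v_0$, those which are $\Pi$-exact have distinct exponents. So \eqref{codim} gives
\begin{equation}\label{volume}
d!\sum_\Pi\vol(T_\Pi)\geq\deg_L(X).
\end{equation}

\section{A formula for the measure}\label{sec_measure}

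In this section, we prove that the tiles are rational polytopes, and compute the measures of the metrics attached to their subdivisions.\\

{\em Metrics and measures.} A \emph{Fubini-Study metric} is one of the form $\frac1a\max_i\log|s_i|$, where the $s_i$ have no common zero. We call uniform limits of such metrics \emph{semi-positive}. We write $\MA(\phi_1,\dots,\phi_d)$ for Chambert-Loir's measure \cite{Ch}, and $\MA(\phi)$ if all entries equal $\phi$.

These measures are positive, multilinear, continuous under uniform limits, and local on $X^{\an}$, and their mass is the intersection number (see \cite{BGM}). They do not charge proper subvarieties \cite{CT}. Applying locality to $\max(\phi,\psi)$ gives, as usual, the comparison principle
\begin{equation}\label{compare}
\int_{\{\phi<\psi\}}\MA(\phi_0,\psi,\dots,\psi)\leq\int_{\{\phi<\psi\}}\MA(\phi_0,\phi,\dots,\phi).
\end{equation}

{\em Envelopes.} For $w\in\dR^V$, put
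\[
u_w=\sup\bigl\{\tfrac1a\log|s|\;\big|\;a\geq1,\ s\in R_a,\ w(s)\leq aw\bigr\}.
\]
This is concave and increasing in $w$, and $u_{w+c\one}=u_w+c$. By \eqref{izumi}, the function $u_w-\chi-\min_vw_v$ is uniformly bounded. For the continuity of envelopes in other settings, see \cite{BFJ,FGK,FHX}. We prove the case we need directly.

\begin{lem}\label{lem_env}
The metric $u_w$ is semi-positive, and in particular continuous.
\end{lem}
\begin{proof}
Take a projection adapted to $V$, and write $\Omega_{\dP}=\mathrm{Jac}\cdot\Omega$ on $X$. Small perturbations of the $x_i$ do not change $\chi$, and finitely many of them have Jacobians without common zero. So for each $y\in X(\Kb)$, one of these projections has $|\mathrm{Jac}|_\chi(y)\geq c$, with $c>0$ independent of $y$. After a linear change of the $x_i$ over $O$, we may assume that $x_1,\dots,x_d$ vanish at $y$.

Let $f\in R_M$ satisfy $w(f)\leq Mw$. Let $a$ be a multiple of $l$, and put $g=f^{a/M}$. Let $R'$ be the normalization of $R^\circ$ in the field generated by $g$. After enlarging $O$, evaluation at a point over $y$ gives a graded ring map $R'\to O[T]$ with $x_0\mapsto T^l$. Let $\bar\lambda$ be its composite with the graded projection $O[T]\to O[x_0]$. Every finite normal extension of the regular two-dimensional ring $O[T]$ is flat, hence split. So Lemma \ref{lem_lift} applies.

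The section $s=\lambda_*(g)$ has degree $a'=a+(d+1)l$. By \eqref{trace}, $w(s)\leq a'w+O(1)$. By the choice of $\bar\lambda$, we have $s\Omega=g\,\Omega_{\dP}$ at $y$, so $|s|_\chi(y)\geq c\,|f|_\chi(y)^{a/M}$. Thus the supremum over $R_{a'}$ alone is at least $u_w-O(1/a)$ on $X(\Kb)$. By density, the same holds on $X^{\an}$.
\end{proof}

{\em The moment map.} Let $G(w)=\ln\sum_v e^{w_v}$. It is smooth, strictly convex modulo $\dR\one$, and has gradient in $\dB$. For $y\in X^{\an}$, the function $w\mapsto u_w(y)-G(w)$ on $\dR^V/\dR\one$ is strictly concave and tends to $-\infty$, uniformly in $y$. Let $\mu(y)$ be its maximum point. By Lemma \ref{lem_env}, $\mu$ is continuous.

\begin{lem}\label{lem_moment}
(a) The image of $\mu$ lies in $P=\bigcup_\Pi T_\Pi$.

(b) If $\rho$ is an interior point of $T_\Pi$ and $b=\nabla G(\rho)$, then $\mu^{-1}(\rho)$ is the fibre of $\dA_\Pi$ over $\xi_b$.
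\end{lem}
\begin{proof}
(a) By density we may assume that $y$ is divisorial. Let $0\neq s\in R_a$ and $\epsilon>0$. By \eqref{codim}, for large $M$ the space $s^MR_{\lfloor\epsilon M\rfloor}$ contains a non-zero linear combination $s^Mr$ of the $\theta_\gamma$. By \eqref{orth}, one of its summands $\theta$ satisfies $w(\theta)\leq w(s^Mr)$ and $w_y(\theta)\geq w_y(s^Mr)$. By \eqref{izumi}, we may scale $r$ so that $w(r)$ and $w_y(r)$ are $O(\epsilon M)$.

Passing to the limit, we find for each $w$ a vector $w'\leq w$, with class in $P$, such that $u_{w'}(y)\geq u_w(y)$. As $G$ is strictly increasing, $\mu(y)\in P$.

(b) By concavity, $\mu(y)=\rho$ if and only if $u_w(y)-\langle b,w\rangle$ is maximal at $\rho$. This holds on the fibre over $\xi_b$, by \eqref{convex} and Lemma \ref{lem_exact}.

Conversely, suppose that it holds at $y$. Lift $\rho$ to $\dR^V$, and choose a norm on the fibre of $L$ at $y$ such that the maximum is $0$. Then
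\begin{equation}\label{aty}
\log|s|(y)\leq\langle b,w(s)\rangle\ \text{ for all }s,\qquad u_\rho(y)=\langle b,\rho\rangle .
\end{equation}
Choose finitely many $\Pi$-exact sections $\sigma_i$, including $\theta_0,\dots,\theta_d$, such that $\rho$ is interior to the convex hull of their weights. We claim that each $\sigma_i$ gives equality in \eqref{aty}.

Fix a small $\delta>0$, and let $s\in R_a$ satisfy $w(s)\leq a\rho$, with $a$ large. If $w_{v_0}(s)>a(\rho_{v_0}-\delta)$, consider a term $c\zeta^az^m$ of $s$ which dominates at $v_0$. Since $\xi_{v_0}$ is interior, $m/a$ is within $O(\delta)$ of $\rho$. So this term is the dominant term of a multiple of a monomial in the $\sigma_i$, in which every $\sigma_i$ occurs at least $\delta'a$ times. Here $\delta'>0$ does not depend on $s$.

Subtract that multiple and repeat. All coefficients lie in one finite extension of $K$, so the process stops. We have written $s$ as a sum of such monomials and a remainder $r$. All summands have $w\leq a\rho$, and $w_{v_0}(r)\leq a(\rho_{v_0}-\delta)$. If the inequality in \eqref{aty} were strict for some $\sigma_i$, we would get $\log|s|(y)\leq a(\langle b,\rho\rangle-\delta'')$, with $\delta''>0$ independent of $s$. This contradicts \eqref{aty} and proves the claim.

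By the claim, the inequality in \eqref{aty} extends to $R_C$. In particular $\trop z(y)=\xi_b$. Now apply it to the tails of the expansion of $f\in R_C$. Their vectors $w$ are bounded above, and $w_{v_0}\to-\infty$. So the expansion converges to $f$ at $y$, which means that $y\in\dA_\Pi$.
\end{proof}

\begin{prop}\label{prop_polytope}
Every tile is a rational polytope.
\end{prop}
\begin{proof}
A convex body whose boundary is covered by finitely many rational hyperplanes is a rational polytope. So it suffices to show that each boundary point of $T_\Pi$ lies on another plane $\Pi'$.

Suppose not. Then some open ball $D\subset\Pi$ meets the interior of $T_\Pi$, is not contained in $T_\Pi$, and meets no other plane. The map $\rho\mapsto\xi_{\nabla G(\rho)}$ is the gradient of the strictly convex function $G|_\Pi$ in the coordinate $m$, up to a translation. So it is an open embedding. Choose an open set $D'\subset D\cap\mathrm{int}\,T_\Pi$ whose image is an open cube. By Lemma \ref{lem_moment}(b), $\dA'=\mu^{-1}(D')$ is an open polyannulus, and on it $\mu$ is $\trop$ followed by a homeomorphism.

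Let $\alpha\in H^d_c(\dA',\dZ)$ be the pull-back of a generator of $H^d_c(D',\dZ)$. That generator maps to zero in $H^d_c(D\cap P,\dZ)$, because a generator of $H^d_c(D,\dZ)$ can be supported outside $T_\Pi$. So it maps to zero in $H^d(P,\dZ)$. By Lemma \ref{lem_moment}(a), $\alpha$ maps to zero in $H^d(X^{\an},\dZ)$. Therefore $\alpha\cdot\Omega\in H^d_c(\dA',\omega)$ maps to zero in $H^d(X^{\an},\omega)$.

The trace map $H^d_c(\,\cdot\,,\omega)\to k$ of rigid analytic Serre duality is compatible with open immersions, and on a polyannulus it is the residue \cite{vdP,Bey}. So the trace of $\alpha\cdot\Omega$ is, up to sign, the constant term of $\Omega/\dlog z=J^{-1}$. This has norm one, a contradiction.
\end{proof}

{\em The measure.} We call a function $F$ on $\dR^V$ \emph{admissible} if it is the maximum of finitely many functions $\langle b,w\rangle+\beta$, with $b\in\dB$ and $\beta$ rational. It defines the semi-positive metric
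\[
\phi_F=\max_w\,(u_w-F(w)).
\]
A \emph{piece} of $F$ is a maximal $d$-dimensional polytope $Q$ in a tile $T_\Pi$ on which $F$ equals one of the functions $\langle b,w\rangle+\beta$. We attach to it the divisorial point $y_Q=\iota(\xi_b)\in\dA_\Pi$. This does not depend on the choice of $b$.

By \eqref{convex} and Lemma \ref{lem_exact}, a section $s\in R_a$ satisfies
\begin{equation}\label{touch}
\tfrac1a\log|s|-F(w(s)/a)=\phi_F\quad\text{at }y_Q
\end{equation}
if and only if it is $\Pi$-exact with weight in $Q$. In particular, different pieces have different points $y_Q$.

\begin{lem}\label{lem_mass}
Let $\phi$ be semi-positive, $y=\iota(\xi)\in\dA_\Pi$ with $\xi$ rational, and $\Delta\subset\Pi$ a convex body. Suppose that a dense set of points of $\Delta$ are weights of $\Pi$-exact sections $s$ with $\frac1a\log|s|\leq\phi$ and equality at $y$. Then $\MA(\phi)(\{y\})\geq d!\vol(\Delta)$.
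\end{lem}
\begin{proof}
Finitely many such sections, together with very small ones, define a Fubini-Study metric $\psi\leq\phi$ with equality at $y$. Their reductions at $y$ are monomials on a torus. So $\MA(\psi)(\{y\})$ is $d!$ times the volume of the convex hull of their weights. By locality, $\MA(\max(\phi,\psi+\epsilon))$ has the same mass at $y$. Let $\epsilon\to0$, and then exhaust $\Delta$.
\end{proof}

\begin{theo}\label{theo_measure}
For every admissible $F$, we have
\[
\MA(\phi_F)=d!\sum_Q\vol(Q)\,\delta_{y_Q},
\]
where $Q$ runs over the pieces of $F$. In particular, equality holds in \eqref{volume}.
\end{theo}
\begin{proof}
The inequality $\geq$ follows from \eqref{touch} and Lemma \ref{lem_mass}. By \eqref{volume}, the right side already has mass at least $\deg_L(X)$.
\end{proof}

\section{A stable reduction theorem}\label{sec_model}

In this section, we show that $\phi_F$ comes from a model. The sections constructed so far only approach the vertices of the pieces. The main point is to reach them.\\

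{\em Sections at the vertices.} We use two results on semi-ampleness. A numerically trivial line bundle on a projective scheme over a finite field is torsion \cite{Ke}. A line bundle on a projective $O$-scheme is semi-ample if it is semi-ample on the generic fibre and on the special fibre; this is due to Cascini-Tanaka \cite{CTa} in characteristic $p$, and to Witaszek \cite[Theorem 1.2]{Wi} in general.

\begin{prop}\label{prop_vertex}
Let $F$ be admissible, $Q\subset T_\Pi$ a piece, and $\rho$ a vertex of $Q$. There is $s\in R_a$, for some $a>0$, such that $\frac1a\log|s|\leq\phi_F$ at the points attached to all pieces of $F$, with equality at $y_Q$, and such that the reduction of $s$ at $y_Q$ is a monomial of exponent $a\rho$.
\end{prop}
\begin{proof}
Lift $\rho$ to $\dQ^V$. There are four steps.\\

{\em Step 1. A mixed measure vanishes.} Consider the admissible function
\[
F_0(w)=\tfrac12F(w)+\tfrac12\Bigl(F(\rho)+\max_v(w_v-\rho_v)\Bigr).
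\]
Since the slopes of $F$ lie in $\dB$, the function $F_0-F$ on $\dR^V/\dR\one$ is non-negative and vanishes only at $\rho$. It is affine on each piece of $F_0$. Let $\epsilon>0$ be rational and smaller than all its non-zero values at vertices of these pieces. Put
\[
\phi_0=\phi_{F_0},\qquad\phi_1=\phi_{\max(F_0,F+\epsilon)},\qquad\cU=\{\phi_1<\phi_0\}.
\]
Then $\phi_1\leq\phi_0\leq\phi_F$ and $\phi_1\leq\phi_F-\epsilon$. So $\cU\supset\{\phi_0>\phi_F-\epsilon\}$.

Let $Q'$ be a piece of $F_0$. For rational $t\in(0,1]$, put $Q'_t=Q'\cap\{F_0-F\geq t\epsilon\}$. Exact sections with weight in $Q'_1$ attain both $\phi_0$ and $\phi_1$ at $y_{Q'}$, so $y_{Q'}\notin\cU$. By the choice of $\epsilon$, the polytope $Q'_t$ is $Q'$ with at most the corner at $\rho$ cut off. Hence
\[
(1-t)Q'+tQ'_1\supset Q'_t,\qquad\vol(Q'_t)=\vol(Q')-O(t^d).
\]
Apply Lemma \ref{lem_mass} to products of exact sections. We find that $\MA((1-t)\phi_0+t\phi_1)$ has mass at least $d!\vol(Q'_t)$ at $y_{Q'}$. By \eqref{volume}, its mass on $\cU$ is $O(t^d)$. But this measure dominates $(1-t)t^{d-1}\MA(\phi_0,\phi_1,\dots,\phi_1)$. Letting $t\to0$, we get
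\begin{equation}\label{mixed}
\MA(\phi_0,\phi_1,\dots,\phi_1)=0\quad\text{on }\cU .
\end{equation}

{\em Step 2. The metric $\phi_0$ has no curvature on $\cU$.} Let $X'\to X$ be a projective alteration. We keep the same letters for pull-backs, so \eqref{mixed} holds on $X'$. Let $H$ be the metric of an ample line bundle on a model of $X'$. We claim that
\begin{equation}\label{flat}
\MA(\phi_0,H,\dots,H)=0\quad\text{on }\cU .
\end{equation}

As $L$ is big on $X'$, there is a non-zero section $\sigma$ of $L^r\otimes H^{-1}$ for some $r$. Scale it so that $\psi=\frac1r(H+\log|\sigma|)\leq\phi_0$. For $C>0$ and $0<\eta<1$, the metric
\[
\psi'=(1-\eta)\phi_0+\eta\max(\psi,\phi_0-C)
\]
is semi-positive and at most $\phi_0$. By \eqref{compare} and \eqref{mixed}, $\MA(\phi_0,\psi',\dots,\psi')$ vanishes on $\{\phi_1<\psi'\}$. By locality, it dominates $(\eta/r)^{d-1}\MA(\phi_0,H,\dots,H)$ on $\{\psi>\phi_0-C\}$. Let $\eta\to0$, and then $C\to\infty$. This proves \eqref{flat} outside $\{\sigma=0\}$, which carries no mass.\\

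{\em Step 3. Replacing $\phi_0$ by a model metric.} Put $\delta=\epsilon/6$, and choose Fubini-Study metrics $h$ and $h_0$ with
\[
\phi_F-3\delta\leq h\leq\phi_F-2\delta,\qquad\phi_0-\delta\leq h_0\leq\phi_0 .
\]
Write $y_Q=\iota(\xi_b)$, where $b$ is a slope of $F$ on $Q$. Every $b'\in\dB$ close to $b$ is a subgradient of $F_0$ at $\rho$. So, by \eqref{convex} and Lemma \ref{lem_exact}, the function $\xi\mapsto(\phi_0-\log|\zeta|)(\iota(\xi))$ is rational affine of slope $\rho$ near $\xi_b$. Moreover $\phi_0=\phi_F>h$ at $y_Q$. Choose a small rational simplex around $\xi_b$ on which this function is affine and $\phi_0>h$. Let $Z$ consist of the images under $\iota$ of its vertices, and of the points attached to all pieces of $F$.

Take a normal projective model of $X$ which has the points of $Z$ among its components, and on which $h$, $h_0$ and $\max(h_0,h-2\delta)$ are defined. By de Jong \cite{dJ}, after a finite extension it has a strictly semistable projective alteration $\sX'$. All points over $Z$ are components of $\sX'$. For a component $E$, let $y_E$ be its point and $f_E\geq0$ its model function.

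Let $\cE$ be the set of components with $h_0>h-2\delta$ at $y_E$. The function $h_0-h+2\delta$ does not change sign on any simplex of the skeleton of $\sX'$. So for $E\in\cE$ we have $\phi_0\geq h-2\delta>\phi_F-\epsilon$ on $\{f_E>0\}$, and this set lies in $\cU$. For $E\notin\cE$ we have $\phi_0<h$ at $y_E$.

Let $D$ be the $\dR$-line bundle on $\sX'$ which extends $L$ and whose metric agrees with $\phi_0$ at every $y_E$. Each $D|_E$ is pseudo-effective, because $\phi_0$ is a limit of Fubini-Study metrics. Let $H$ be ample on $\sX'$. The signed measure $\mathrm{dd}^cf_E\wedge c_1(H)^{d-1}$ is supported on the points of the components, where $D=\phi_0$. Integration by parts and \eqref{flat} therefore give, for $E\in\cE$,
\[
D\cdot H^{d-1}\cdot E=\int f_E\,\MA(\phi_0,H,\dots,H)=0 .
\]
A pseudo-effective class of degree zero is numerically trivial. So $D|_E\equiv0$ for all $E\in\cE$.

These are rational affine conditions on the values of $D$ at the $y_E$. Hence we can perturb $D$ to a $\dQ$-line bundle, keeping these conditions, all values which were already rational, and any finitely many strict inequalities. After this we have:
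\begin{itemize}
\item $D|_E\equiv0$ for $E\in\cE$, and $D<h$ at $y_E$ for $E\notin\cE$;
\item $D=\phi_0$ over $y_Q$ and over the vertices of the simplex;
\item $D\leq\phi_F$ over the points attached to all pieces of $F$.
\end{itemize}
For the last item, note that $\phi_F$ takes rational values at these points.\\

{\em Step 4. Semi-ampleness.} The metric $\max(D,h)$ is defined by a $\dQ$-line bundle $D'$ on a normal blow-up $\sY$ of $\sX'$. We have $D'=D+G_1=h+G_2$, where $G_1$ and $G_2$ are effective vertical divisors with disjoint supports. Let $Y$ be the reduced preimage of $\bigcup_{E\in\cE}E$. By the first item above, $Y$ and $\operatorname{Supp}G_1$ cover the special fibre of $\sY$.

Since the residue field is finite, a multiple of $D$ is trivial on $Y$. A trivialization gives a section of a multiple of $D'|_Y$ which vanishes exactly along $G_1$. A high power of it extends by zero to the reduced special fibre. On the other hand, the sections defining $h$ generate a multiple of $D'$ outside $G_2$, hence along $G_1$. So $D'$ is semi-ample on the reduced special fibre, and by Frobenius on the whole special fibre. It is semi-ample on the generic fibre, where it is the pull-back of $L$. Therefore it is semi-ample on $\sY$.

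Choose a section of a multiple of $D'$ which vanishes on no component of the special fibre, and let $s\in R_a$ be its norm to $X$. At a point of $Z$, the value of $\frac1a\log|s|$ is an average of the values of $\max(D,h)$ over that point. This gives the required inequalities. It also gives $\frac1a\log|s|=\phi_0$ at $y_Q$ and at the vertices of the simplex around it. So the convex function $\log|s/\zeta^a|\circ\iota$ is affine of slope $a\rho$ near $\xi_b$. This is the assertion on the reduction.
\end{proof}

{\em The model.} We can now prove the main theorem.

\begin{theo}[\textbf{Toric minimal models}]\label{theo_main}
Let $X$ be maximally degenerate, $L$ ample, and $F$ admissible. After a finite extension of $K$, the metric $\phi_F$ is defined by a normal projective model $\sX$ and an ample line bundle $\sL$ extending a power $L^a$, with the following properties.

(a) The special fibre $\widetilde{\sX}$ is reduced, and its components $Y_Q$ correspond to the pieces $Q$ of $F$. The normalization of $(Y_Q,\sL)$ is the polarized toric variety of the polytope $aQ$.

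(b) The form $\Omega$ generates the dualizing sheaf of $\sX$. It reduces to an invariant form on each torus.

(c) The pair $(\sX,\widetilde{\sX})$ is log canonical.
\end{theo}
\begin{proof}
Take the sections of Proposition \ref{prop_vertex}, for all $Q$ and $\rho$, and raise them to a common degree $a$. Add very small multiples of a basis of $R_a$. These sections embed $X$ in a projective space. Let $\sX$ be the normalization of the closure of $X$, and $\sL$ the pull-back of $\mathcal{O}(1)$. After a finite extension, $\widetilde{\sX}$ is reduced with geometrically irreducible components. The metric $\psi$ of this model equals $\phi_F$ at every $y_Q$.

The reductions of our sections at $y_Q$ include the monomials at all vertices of $aQ$. So $y_Q$ is a component $Y_Q$ of $\widetilde{\sX}$. Its function field is generated by the reductions of the rescaled $z_i$. By Kouchnirenko's theorem, $d$ general linear combinations of the vertex monomials meet in $d!\vol(aQ)$ moving points, counted with multiplicity. As $\sL$ is ample, it follows that
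\[
\sL^d\cdot Y_Q\geq d!\vol(aQ),
\]
and that the inequality is strict if these monomials have a common zero on $Y_Q$.

By Theorem \ref{theo_measure}, the right sides add up to $a^d\deg_L(X)$. Hence there are no other components, and there are no common zeros. So the vertex monomials define a finite morphism on the normalization of $Y_Q$. They do the same on the toric variety of $aQ$, which has the same function field. The two normal varieties therefore coincide, which proves (a). Moreover $\MA(\psi)=\MA(\phi_F)$, so $\psi=\phi_F$ by the uniqueness theorem of Yuan and Zhang \cite{YZ}.

By Lemma \ref{lem_exp}(b), $\|\Omega\|_{y_Q}=1$ for all $Q$. So $\Omega$ generates the reflexive sheaf $\omega_{\sX}$ in codimension one, hence everywhere. Its reduction is a constant multiple of $\dlog z$, because the constant term of $J$ dominates. This proves (b).

For (c), since $X$ is smooth, it suffices to consider a vertical prime divisor $E$, of multiplicity $e$, on a normal modification $\sY$ of $\sX$. We must show that $\operatorname{ord}_E\Omega\geq e-1$. Let $f$ be a rational function with $\operatorname{ord}_Ef=1-e$, and work at the generic point of $E$. Let $\sY'$ be a normalized base change with reduced special fibre, over a ring $O'$ with uniformizer $\varpi'$. By Proposition \ref{prop_theta}(a),
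\[
\varpi f\Omega\in\varpi'\omega_{\sY'}\subset\varpi'(\omega_{\sY}\otimes_OO').
\]
Since $\varpi f\Omega$ is defined over $O[1/\varpi]$, it lies in $\varpi\omega_{\sY}$. This is the required inequality.
\end{proof}

\begin{rem}
The hypothesis is also necessary. Suppose that a model has a toric component on which $\Omega$ reduces to an invariant form. Lifts of the toric coordinates give a local isomorphism near the corresponding point of $X^{\an}$, and \eqref{chart} holds on a nearby polyannulus. We have not shown that maximally unipotent $\ell$-adic monodromy implies \eqref{chart}. We also make no claim on the local structure of $\sX$ beyond (a)--(c), so $\sX$ need not be a toric degeneration in the stricter sense of \cite{GS}.
\end{rem}

\end{document}
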